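\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{algorithm,algorithmic}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\dens}{\operatorname{dens}}
\newcommand{\yes}{\textsc{Yes}}
\newcommand{\no}{\textsc{No}}

\title{Access to Data and Number of Passes:\\ A Linear Lower Bound for Deterministic Approximate Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper asks how many times an algorithm with near-linear memory must read the edges of a graph in order to approximate its maximum matching. Ahn and Guha obtained a $(1-\epsilon)$-approximation with $O(p/\epsilon)$ rounds of access and $O(n^{1+1/p})$ space. The published lower bounds on the number of semi-streaming passes are only logarithmic in $1/\epsilon$.

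We prove that every deterministic semi-streaming algorithm needs $\Omega(1/\epsilon)$ passes, for all $\epsilon\geq 1/\log\log n$. The bound is unconditional. It holds for unweighted bipartite graphs in insertion-only streams, and for the easier task of estimating the size of the matching. For fixed $\epsilon$ it holds even with $n^{1+\Omega_\epsilon(1/\log\log n)}$ bits of memory. The proof combines a fooling set argument with a family of dual solutions that are sums of nearly independent terms, so that each additional pass increases their range by only a constant. The argument does not apply to randomized algorithms.
\end{abstract}

\section{Introduction}

When a graph is too large for memory, the main cost of an algorithm is the number of times it returns to the data. For maximum matching, one pass and $O(n\log n)$ bits give a $\frac12$-approximation. A $(1-\epsilon)$-approximation is obtained by iterating: keep a few edges, compute a dual solution for them, and go back for edges that violate it. Ahn and Guha \cite{AG} showed that $O(p/\epsilon)$ such rounds suffice with $O(n^{1+1/p})$ space, even for weighted nonbipartite graphs. In the semi-streaming model, where the space is $n\cdot\mathrm{polylog}\,n$, this gives $O(\epsilon^{-1}\log n)$ passes. For bipartite graphs a deterministic auction \cite{ALT} uses $O(\epsilon^{-2})$ passes, with no dependence on $n$.

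Both bounds are at least linear in $1/\epsilon$. Must the number of passes be so large? The length of augmenting paths does not answer this question, since an algorithm may follow an arbitrarily long path among the edges it has stored. The published lower bounds leave room for an algorithm with $O(\log\frac1\epsilon)$ passes \cite{AS}.

\medskip\noindent{\bf Our Results:}
We show that a deterministic semi-streaming algorithm needs
\[
\Omega\bigl(\min\{1/\epsilon,\ \log\log n\}\bigr)
\]
passes to approximate the maximum matching size of a bipartite graph within a factor $1-\epsilon$. More precisely, there is an absolute constant $c>0$ such that, for $1\le r\le c\log\log n$, reaching accuracy $\epsilon=1/(2400r)$ in $r$ passes requires more than $n^{1+c^r/\log\log n}$ bits (Theorem~\ref{thm:matching}). Running time is unrestricted. The bound carries over to finding a matching, to weighted matching and $b$--matching, and, by K\H{o}nig's theorem, to bipartite vertex cover.

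For fixed $\epsilon$, the deterministic pass complexity of bipartite matching therefore lies between $\Omega(1/\epsilon)$ and $O(1/\epsilon^2)$. We do not close this gap. We also prove nothing about randomized algorithms. In particular the theorem applies to the algorithms of \cite{ALT,FMU,AJJST,Chen}, but not to the sampling algorithm of \cite{AG}.

The hard inputs are built by the adversary outlined in Algorithm~\ref{alg:adv}. The stream is divided between two teams of players, so that a pass consists of two turns. The edges are indexed by the leaves of a tree of depth $2r$, and the adversary descends one level in each turn.

\begin{algorithm}[H]
{\small
\begin{algorithmic}[1]
\STATE Start at the root. Every input is a candidate for every player.
\FOR{$j=0,\dots,2r-1$}
\STATE Let team $j\bmod 2$ stream its edges. Keep the candidates that lead to the most common memory states.
\STATE Move to a child below which these candidates are still almost unconstrained.
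\STATE For the other team, spread the edges below this child over almost all vertices, and confine the edges below its siblings to a small set of vertices.
\ENDFOR
\STATE At the leaf, spreading gives a large matching and confining gives a small vertex cover.
\end{algorithmic}}
\caption{An adversary for $r$ passes\label{alg:adv}}
\end{algorithm}

\noindent{\bf New Instances:}
The instances are easiest to describe with weights, which we remove later. Let $V$ be a set of \emph{sites}. Each site has a left and a right vertex, joined by an edge of weight $W$. An \emph{arc} $u\to v$ is an edge of weight $W+1$ from the left vertex of $u$ to the right vertex of $v$. Without arcs the optimum is $W|V|$. Each pair of opposite arcs $u\to v$, $v\to u$ allows a gain of $2$.

A \emph{potential} $h:V\to\{0,\dots,W\}$ defines a dual solution of cost $W|V|$, which pays $h(v)$ at the left vertex of $v$ and $W-h(v)$ at the right vertex. It is feasible exactly when
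\begin{equation}\label{eq:arc}
h(u)\ \ge\ h(v)+1\qquad\text{for every arc }u\to v .
\end{equation}
An algorithm with accuracy $\epsilon\ll 1/W$ must therefore distinguish two situations. In the first there are $\Omega(|V|)$ disjoint pairs of opposite arcs. In the second, \eqref{eq:arc} can be satisfied after deleting a few sites. The question is how large $W$ must be if this is to take $r$ passes.

Our potential is a sum of $O(r)$ terms, one for each level of the tree. Each term is roughly Gaussian, and an arc may shift it by a constant. If each term has standard deviation $\Theta(\sqrt r)$, then shifting all of them at once changes their joint distribution by only a constant in total variation. This leaves room for $\Omega(|V|)$ disjoint pairs. The sum of the terms has standard deviation $\Theta(r)$, so $W=O(r)$ is enough.

\medskip\noindent{\bf Related Work:}
Algorithms whose number of passes depends only on $\epsilon$ begin with McGregor \cite{McG}. The dependence is $O(\epsilon^{-2})$ for bipartite graphs \cite{ALT}, and this is tight for that particular algorithm \cite{KNWW}. It is polynomial for general graphs \cite{FMU}; see \cite{Chen,Terao} for recent improvements. With a factor of $\log n$, a linear or nearly linear dependence on $1/\epsilon$ is known \cite{AG,AJJST,Assadi}.

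The closest lower bound is that of Assadi and Sundaresan \cite{AS}. They showed that $\Omega(\log\frac1\epsilon)$ passes are needed, even with randomization, under a hypothesis on Ruzsa--Szemer\'edi graphs. As reported in \cite{Terao}, Assadi, Konrad, Naidu and Sundaresan later removed the hypothesis for algorithms that output a matching. An $\Omega(1/\epsilon)$ bound was known for the much smaller space $n^{o(1)}$ \cite{AN}. Other lower bounds concern one pass \cite{GKK,Kap,AJX}, exact matching \cite{GO}, or streams with deletions \cite{ABKNS}.

Several of our ingredients are borrowed. Shifting lattice points along nearly orthogonal directions goes back to Fischer et al.\ \cite{FLNRRS}, and was brought to streaming in \cite{GKK,Kap}. The blueprints of Assadi, Jiang and Xiang \cite{AJX} use the idea that a decoy edge is harmless if it preserves all later coordinates. The hardness of telling equal sets from spread sets deterministically, and its proof by first giving all players the same input, are due to Chakrabarti and Kale \cite{CK}. The removal of weights is the unfolding of Kao et al.\ \cite{KLST}. The contributions here are the alternating Gaussian potential and a nested fooling argument that survives many passes. The proofs use only Chernoff--Hoeffding bounds and Chebyshev's inequality.

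\medskip\noindent{\bf Roadmap:}
Section~\ref{sec:frame} defines the players and proves the main theorem about the adversary (Theorem~\ref{thm:adv}), without reference to graphs. Section~\ref{sec:match} applies it to matching. Section~\ref{sec:geom} constructs the potentials, and Section~\ref{sec:unfold} proves the bounds on the matching size.

\section{Adversaries for Deterministic Algorithms}\label{sec:frame}

\subsection{The Framework}

An algorithm with space $S$ has at most $2^S$ memory states. Its next state is an arbitrary function of its current state and the next item of the stream. Its output is a function of its final state. All passes see the same stream. We write $[q]=\{1,\dots,q\}$, and $\log$ is to base $2$.

Fix a number of passes $r\ge1$, a finite set $V$ of sites, and integers $\kappa\ge8$ and $K\ge2$. Let $L=2r$ and $G_0=1$. For $0\le j\le L$ put
\begin{equation}\label{eq:par}
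q_j=\kappa G_j,\qquad G_{j+1}=q_j^2G_j,\qquad T=G_{L+1}=\kappa^{3^{L+1}-1},\qquad \gamma=\frac1{8T}.
\end{equation}

\begin{definition}[The tree]
The tree has all its leaves at depth $L$. A node at depth $j<L$ has $B_j=K^{2^{L-1-j}}$ children, numbered by $[B_j]$. We set $B_L=1$. For two leaves, $j(\lambda,\lambda')$ is the depth of their last common ancestor, so that $j(\lambda,\lambda)=L$.
\end{definition}

The tree has at most $K^{2^L}$ nodes, and
\begin{equation}\label{eq:B}
B_j=K\prod_{j<j'<L}B_{j'}\qquad (j<L).
\end{equation}

\begin{definition}[Players and inputs]
There are two teams, $0$ and $1$. Team $b$ \emph{owns} the depths $j\in\{0,\dots,L\}$ with $j\not\equiv b\pmod 2$. It has one player for every choice of
\begin{itemize}
\item a \emph{replica index} $i_j\in[q_j^2]$ for each owned depth $j$, and
\item a \emph{child index} $c_j\in[B_j]$ for each owned depth $j<L$.
\end{itemize}
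Let $\D^b_{L+1}$ be a one-point set, and define
\[
\D^b_j=
\begin{cases}
[q_j]^V\times\D^b_{j+1}&\text{if team $b$ owns $j$},\\
(\D^b_{j+1})^{B_j}&\text{otherwise}.
\end{cases}
\]
The input of a player of team $b$ is an element $\sigma\in\D^b_0$.
\end{definition}

An input $\sigma$ has a \emph{restriction} $\sigma|\nu\in\D^b_j$ to each node $\nu$ of depth $j$. At the root it is $\sigma$ itself. If $j$ is not owned, then $\sigma|\nu$ is a $B_j$-tuple, and its $c$-th entry is the restriction to the $c$-th child. If $j$ is owned, then $\sigma|\nu=(X,\sigma')$. In this case we write $X_\nu(\sigma)=X$, and $\sigma'$ is the restriction to every child of $\nu$. The \emph{territory} of a string $X\in[q]^V$ is
\[
\tau(X)=\{u\in V: X(u)=1\}.
\]

\begin{definition}[Holding]\label{def:hold}
A player with input $\sigma$ \emph{holds} the pair $(\lambda,u)$, where $\lambda$ is a leaf and $u$ is a site, if both of the following are true.
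\begin{enumerate}[(h1)]
\item At every owned depth $j<L$, the path to $\lambda$ takes the child numbered $c_j$.
\item At every node $\nu$ of owned depth on this path, $u\in\tau(X_\nu(\sigma))$.
\end{enumerate}
\end{definition}

Each player contributes a segment of the stream, which may be any function of its identity and its input. The stream lists the segments of team $0$ in a fixed order, followed by those of team $1$. Thus $r$ passes consist of $L$ \emph{turns}, numbered from $0$, and turn $j$ belongs to team $j\bmod2$.

\begin{theorem}\label{thm:adv}
Consider a deterministic $r$-pass algorithm with space $S$, and suppose that
\begin{equation}\label{eq:cond}
\gamma|V|\ge2\qquad\text{and}\qquad K\ge2T\Bigl(1+\frac{S}{\gamma|V|}\Bigr).
\end{equation}
Then there are a leaf $\lambda^*$, sets $Y,Z\subseteq V$ of size at most $2(L+1)|V|/\kappa$, and two assignments of inputs, \yes\ and \no, on which the algorithm ends in the same state, such that:
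\begin{enumerate}[(i)]
\item In \yes, for every $u\notin Y$, each team has a player that holds $(\lambda^*,u)$.
\item In \no, if a player of team $b$ holds $(\lambda,u)$ and $j(\lambda,\lambda^*)\not\equiv b\pmod2$, then $u\in Z$.
\end{enumerate}
\end{theorem}

\noindent{\bf The Intuition behind the Setup:}
At a depth that its team does not own, a player has separate data for each child. If there are many children, the algorithm learns little about most of them. At an owned depth, the children are divided among different players. These players all draw their inputs from one set of candidates. The algorithm cannot tell whether they drew the same candidate, which confines them to one small territory, or different candidates, whose territories cover almost everything. So any child can be made the only one that is spread. The two teams alternate: the team that has just spoken determines a good child, and the other team is made to agree with that choice.

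\subsection{Proof of Main Theorem}

We first show that a dense set of strings permits both confining and spreading.

\begin{lemma}\label{lem:spread}
Let $q\ge8$ and $0<\gamma\le1/(8q^2)$. Suppose that $\X\subseteq[q]^V$ has at least $2^{-\gamma|V|}q^{|V|}$ elements. Then there are $X_1,\dots,X_{q^2}\in\X$, not necessarily distinct, with
\[
|\tau(X_1)|\le\frac{2|V|}q
\qquad\text{and}\qquad
\Bigl|V\setminus\bigcup_i\tau(X_i)\Bigr|\le\frac{|V|}q .
\]
\end{lemma}
\begin{proof}
Let $X$ be uniform in $[q]^V$, and let $R\subseteq V$ be any fixed set with $|R|>|V|/q$. The Chernoff bounds give
\[
\Pr\Bigl[|\tau(X)|>\frac{2|V|}q\Bigr]\le e^{-|V|/(3q)},
\qquad
\Pr\Bigl[|\tau(X)\cap R|<\frac{|R|}{2q}\Bigr]\le e^{-|V|/(8q^2)} .
\]
Both are smaller than $2^{-\gamma|V|}$. By the first bound, $\X$ contains a suitable $X_1$. By the second, as long as more than $|V|/q$ sites are uncovered, some member of $\X$ covers at least a $1/(2q)$ fraction of them. We have $q^2-1$ such choices to make, and $(1-\frac1{2q})^{q^2-1}\le 1/q$ for $q\ge8$.
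\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:adv}]
We build a path $\nu_0,\dots,\nu_L=\lambda^*$ from the root. At stage $j$ the nodes $\nu_0,\dots,\nu_j$ have been chosen. A player is \emph{active} at this stage if, at each depth $j'<j$ that its team owns, $c_{j'}$ is the number of the child $\nu_{j'+1}$. Active players of one team form a \emph{group} if they have the same replica indices at these depths. Each team has at most $G_j\le T$ groups.

Every inactive player has been assigned an input. Every group $g$ of team $b$ has a set $\I_g\subseteq\D^b_0$ of \emph{candidates}, and we put $\dens(g)=|\I_g|/|\D^b_j|$. We maintain three properties.
\begin{enumerate}[({a}1)]
\item Give each active player any candidate of its group, allowing different players of a group to receive different candidates. The memory states at the ends of the segments in turns $0,\dots,j-1$ do not depend on these choices.
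\item The map $\sigma\mapsto\sigma|\nu_j$ is injective on $\I_g$. For each owned depth $j'<j$, the string $X_{\nu_{j'}}(\sigma)$ is the same for all $\sigma\in\I_g$.
\item Each group of team $j\bmod2$ has density at least $2^{-\gamma|V|}$. Each group of the other team has density at least $2^{-\gamma|V|/2}$.
\end{enumerate}
At stage $0$ each team is a single group, and we take $\I_g=\D^b_0$. The set of inputs available to a player will only shrink, so memory states that have been fixed remain fixed. Let $j<L$ and $b=j\bmod2$. We reach stage $j+1$ in three steps.

\smallskip\noindent\emph{Step 1: the turn of team $b$.}
Process the players of team $b$ in stream order. When we reach a player, the state before its segment is already determined. If the player is inactive, so is the state after its segment. If it is active and belongs to $g$, partition the current set $\I_g$ by the state in which this player's segment would leave the algorithm, and replace $\I_g$ by a largest part. This determines the next state and lowers $\dens(g)$ by a factor of at most $2^S$. When the turn ends, (a1) holds for turn $j$ as well.

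Team $b$ does not own depth $j$. By \eqref{eq:B}, it therefore has at most $T\prod_{j<j'<L}B_{j'}=TB_j/K$ active players. Hence after the turn
\begin{equation}\label{eq:after}
\prod_g\dens(g)\ \ge\ 2^{-T\gamma|V|-STB_j/K},
\end{equation}
where $g$ ranges over the groups of team $b$.

\smallskip\noindent\emph{Step 2: the choice of a child.}
For $c\in[B_j]$, let $\dens_c(g)$ be the fraction of $\D^b_{j+1}$ that occurs as the restriction of a member of $\I_g$ to the $c$-th child of $\nu_j$. A set of tuples is contained in the product of its projections. Together with (a2), this gives $\dens(g)\le\prod_c\dens_c(g)$. By \eqref{eq:after}, some $c$ satisfies
\[
\prod_g\dens_c(g)\ \ge\ 2^{-T\gamma|V|/B_j-ST/K}\ \ge\ 2^{-T(\gamma|V|+S)/K}\ \ge\ 2^{-\gamma|V|/2}.
\]
Here we used $B_j\ge K$ and \eqref{eq:cond}. Every factor is at most $1$, so every factor is at least $2^{-\gamma|V|/2}$. Let $\nu_{j+1}$ be the $c$-th child. In each group of team $b$, keep exactly one candidate for each restriction to $\nu_{j+1}$ that occurs. Now (a2) and (a3) hold for team $b$ at stage $j+1$.

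\smallskip\noindent\emph{Step 3: splitting the other team.}
Let $g$ be a group of team $b'=1-b$, which owns depth $j$. Its density $\rho$ is at least $2^{-\gamma|V|/2}$. For $X\in[q_j]^V$, define
\[
\I_g(X)=\{\sigma\in\I_g: X_{\nu_j}(\sigma)=X\},
\qquad
\X=\bigl\{X:\ |\I_g(X)|\ge\tfrac\rho2\,|\D^{b'}_{j+1}|\bigr\}.
\]
By (a2), each $\I_g(X)$ has at most $|\D^{b'}_{j+1}|$ elements. So $\X$ contains at least a $\rho/2$ fraction of all strings. Since $\gamma|V|\ge2$, we have $\rho/2\ge2^{-\gamma|V|}$. Also $\gamma\le1/(8q_j^2)$ by \eqref{eq:par}. Lemma~\ref{lem:spread} thus provides strings $X_{g,1},\dots,X_{g,q_j^2}\in\X$. Add $\tau(X_{g,1})$ to $Z$, and add the sites outside $\bigcup_i\tau(X_{g,i})$ to $Y$. Both sets are initially empty.

The players of $g$ with $c_j\ne c$ become inactive, and each is assigned an element of $\I_g(X_{g,1})$. The players of $g$ with $c_j=c$ and $i_j=i$ form a new group, whose candidates are $\I_g(X_{g,i})$. Restriction to $\nu_{j+1}$ is injective on this set, and its density at stage $j+1$ is at least $\rho/2\ge2^{-\gamma|V|}$. So (a2) and (a3) hold for team $b'$ at stage $j+1$.

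\smallskip\noindent\emph{The leaf.}
At stage $L$ all passes are over. Depth $L$ is even, so team $1$ owns it. For each group $g$ of team $1$, choose strings $X_{g,i}$ and enlarge $Y$ and $Z$ as in Step 3. In \yes, a player of $g$ with $i_L=i$ receives the element of $\I_g(X_{g,i})$. In \no, every player of $g$ receives the element of $\I_g(X_{g,1})$. The active players of team $0$ receive any candidates of their groups. By (a1), the two assignments lead to the same final state.

At depth $j$ at most $G_j$ groups contribute to $Y$ and $Z$, and each adds at most $2|V|/q_j$ sites to either set. Since $q_j=\kappa G_j$, both sets have size at most $2(L+1)|V|/\kappa$.

To prove (i), fix a team and a site $u\notin Y$. Go through the owned depths in increasing order. At depth $j$, the replica indices chosen so far name a group $g$. Since $u\notin Y$, there is an $i$ with $u\in\tau(X_{g,i})$, and we set $i_j=i$. The player with these replica indices, and with child indices that follow the path to $\lambda^*$, holds $(\lambda^*,u)$.

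To prove (ii), suppose that a player holds $(\lambda,u)$ in \no, and that its team owns $j=j(\lambda,\lambda^*)$. By (h1), the player is active at stage $j$, say in group $g$. If $j<L$, its child index $c_j$ leads away from $\lambda^*$, so Step 3 gave it an input from $\I_g(X_{g,1})$. If $j=L$, the same is true by the definition of \no. The node $\nu_j$ lies on the path to $\lambda$, so (h2) gives $u\in\tau(X_{g,1})\subseteq Z$.
\end{proof}

\section{Bipartite Matching}\label{sec:match}

We now turn held pairs into arcs. Theorem~\ref{thm:adv} says nothing about a pair $(\lambda,u)$ of team $b$ with $j(\lambda,\lambda^*)\equiv b\pmod 2$. The corresponding arcs must therefore satisfy \eqref{eq:arc} wherever they appear. The next lemma provides potentials with this property. For positive integers $d$ and $M$, put
\[
W=200(L+1),\qquad m=\bigl\lceil16\sqrt{d(L+1)}\,\bigr\rceil,\qquad \zeta=\frac{2m^3+m}3 .
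\]

\begin{lemma}[Potentials; proved in Section~\ref{sec:geom}]\label{lem:geom}
Suppose the tree has at most $\exp\bigl(d/(64(L+1)^4)\bigr)$ nodes. There is a set $V=V^-\sqcup V^+$ of $2M\zeta^d$ sites and, for each leaf $\lambda$, a set $\Pi_\lambda\subseteq V^-\times V^+$ and a function $h_\lambda:V\to\Z$, with the following properties.
\begin{enumerate}[(g1)]
\item $\Pi_\lambda$ consists of at least $|V|/4$ pairs, no two of which share a site. No pair belongs to two different leaves.
\item $0\le h_\lambda(v)\le W$ for all but at most $|V|/16$ sites $v$.
\item For all leaves $\lambda,\lambda'$ and all $(v^-,v^+)\in\Pi_{\lambda'}$,
\[
(-1)^{j(\lambda,\lambda')}\bigl(h_\lambda(v^+)-h_\lambda(v^-)\bigr)\ \ge\ 1 .
\]
\end{enumerate}
\end{lemma}

\begin{definition}[The graph of a set of arcs]\label{def:graph}
Consider a collection of arcs between distinct sites, each carrying a label in $\Z_T$. Its graph has left vertices $(v,i,a)$ with $1\le i\le W+1$ and right vertices $(v,i,a)$ with $0\le i\le W$, where $v\in V$ and $a\in\Z_T$. The edges are as follows.
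\begin{itemize}
\item A \emph{base edge} joins left $(v,i,a)$ to right $(v,i,a)$, for all $v$, all $a$, and $1\le i\le W$.
\item An arc $u\to v$ with label $z$ joins left $(u,i,a)$ to right $(v,i-1,a+z)$, for all $a$ and $1\le i\le W+1$.
\end{itemize}
\end{definition}

This is an unweighted bipartite graph on $2(W+1)T|V|$ vertices. The labels serve only to keep the edges of different players distinct. Let $\mu$ be the size of its maximum matching.

\begin{lemma}[Primal and dual bounds; proved in Section~\ref{sec:unfold}]\label{lem:unfold}
\leavevmode
\begin{enumerate}[(i)]
\item If there are $k$ disjoint pairs of sites, each joined by arcs in both directions, then $\mu\ge T(W|V|+2k)$.
\item Let $h:V\to\Z$ take a value outside $[0,W]$ on at most $k$ sites. If every arc $u\to v$ has $h(u)\ge h(v)+1$ or $u\in Z$, then $\mu\le T\bigl(W|V|+k+(W+1)|Z|\bigr)$.
\end{enumerate}
\end{lemma}

An algorithm \emph{has accuracy $\epsilon$} if it always outputs a number in $[(1-\epsilon)\mu,\mu]$. The two lemmas and Theorem~\ref{thm:adv} give the lower bound.

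\begin{theorem}\label{thm:matching}
There is an absolute constant $c>0$ such that the following holds for all sufficiently large $n$ and all integers $1\le r\le c\log\log n$. No deterministic $r$-pass algorithm with at most
\[
n^{1+c^r/\log\log n}
\]
bits of memory has accuracy $1/(2400r)$ on all simple bipartite graphs with $n$ vertices.
\end{theorem}

\begin{proof}
\emph{Parameters.}
Write the space as $S\le n\Lambda$, where $\Lambda=n^{c^r/\log\log n}$. Let
\[
\kappa=32(W+1)(L+1),\qquad K=\lceil18T^4\Lambda\rceil,\qquad d=\Bigl\lfloor\frac{\log n}{4\log\log n}\Bigr\rfloor .
\]
By \eqref{eq:par} and $L=2r$, there is an absolute constant $C$ such that
\[
\log T\le C^r\qquad\text{and}\qquad 64(L+1)^4\,2^L\ln K\le C^r(1+\log\Lambda).
\]
Choose $c$ so small that $Cc\le1/20$, $c\log C\le1/2$ and $c\log(1/c)\le1/3$. Then, for large $n$,
\[
C^r\le\sqrt{\log n}\le d/2\qquad\text{and}\qquad C^r\log\Lambda\le\frac{\log n}{20\log\log n}\le d/2 .
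\]
The tree has at most $K^{2^L}$ nodes, so it satisfies the hypothesis of Lemma~\ref{lem:geom}.

For large $n$ we have $m\le\log n$, and hence $\zeta^d\le m^{3d}\le n^{3/4}$. Also $4(W+1)T\le T^2\le n^{1/4}$. Thus $M=\lfloor n/(4(W+1)T\zeta^d)\rfloor$ is positive. With this choice, the graph of Definition~\ref{def:graph} has more than $n/2$ and at most $n$ vertices. We pad it to $n$ with isolated vertices. Since $|V|\ge n/T^2$ and $T\le2^{\sqrt{\log n}}$, we get $\gamma|V|\ge2$. Moreover
\[
2T\Bigl(1+\frac S{\gamma|V|}\Bigr)\le2T(1+8T^3\Lambda)\le K .
\]
So \eqref{eq:cond} holds.

\smallskip\noindent\emph{The stream.}
Each team has at most $T$ tuples of replica indices. Number them by distinct elements of $\Z_T$, and let each player use its number as the label of all its arcs. For each leaf $\lambda$ and each $(v^-,v^+)\in\Pi_\lambda$:
\begin{itemize}
\item a player of team $0$ that holds $(\lambda,v^+)$ contributes the arc $v^+\to v^-$;
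\item a player of team $1$ that holds $(\lambda,v^-)$ contributes the arc $v^-\to v^+$.
\end{itemize}
A player's segment lists the edges of its arcs. The first player also lists the base edges.

No edge appears twice. Indeed, an edge that is not a base edge determines its arc and its label. The direction of the arc determines the team, and by (g1) its endpoints determine the leaf. The leaf determines the child indices by (h1), and the label determines the replica indices.

\smallskip\noindent\emph{The two values.}
Apply Theorem~\ref{thm:adv}. By the choice of $\kappa$, both $Y$ and $Z$ have size at most $|V|/(16(W+1))\le|V|/32$.

In \yes, every pair of $\Pi_{\lambda^*}$ that avoids $Y$ carries arcs in both directions. There are at least $|V|/4-|V|/32=7|V|/32$ such pairs. Lemma~\ref{lem:unfold}(i) gives
\[
\mu_{\yes}\ \ge\ T|V|\bigl(W+\tfrac7{16}\bigr).
\]

In \no, let $h=h_{\lambda^*}$, and consider an arc $u\to v$ that team $b$ contributes for a leaf $\lambda$. If $j(\lambda,\lambda^*)\equiv b\pmod2$, then $h(u)\ge h(v)+1$ by (g3) and the direction of the arc. Otherwise $u\in Z$ by Theorem~\ref{thm:adv}(ii). Lemma~\ref{lem:unfold}(ii) and (g2) give
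\[
\mu_{\no}\ \le\ T|V|\bigl(W+\tfrac1{16}+\tfrac1{16}\bigr)=T|V|\bigl(W+\tfrac18\bigr).
\]

Finally, $\epsilon=1/(2400r)$ is at most $1/(800(2r+1))=1/(4W)$, and
\[
\Bigl(1-\frac1{4W}\Bigr)\Bigl(W+\frac7{16}\Bigr)=W+\frac3{16}-\frac7{64W}>W+\frac18 .
\]
Hence $(1-\epsilon)\mu_{\yes}>\mu_{\no}$. The algorithm gives the same output on both streams, so it is wrong on one of them.
\end{proof}

\begin{corollary}
A deterministic algorithm with accuracy $\epsilon$ and at most $n\,2^{\sqrt{\log n}}$ bits of memory makes $\Omega(\min\{1/\epsilon,\log\log n\})$ passes. In particular, this holds for every deterministic semi-streaming algorithm.
\end{corollary}
\begin{proof}
Let $r=\lfloor\min\{1/(2400\epsilon),\,c\log\log n\}\rfloor$. If $r=0$, the claim follows because one pass is necessary. Otherwise $c\log(1/c)\le1/3$ gives $c^r\ge(\log n)^{-1/3}$. So for large $n$ the space bound of Theorem~\ref{thm:matching} exceeds $n\,2^{\sqrt{\log n}}$, and $r$ passes do not suffice.
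\end{proof}

Determinism is used in Step 1 of the adversary. A randomized algorithm can compare territories on a random sample of sites, and so tell confining from spreading with very little memory. Whether randomized algorithms also need $\Omega(1/\epsilon)$ passes for fixed $\epsilon$ is left open.

\section{Proof of Lemma~\ref{lem:geom}}\label{sec:geom}

\noindent{\bf Directions.}
Let $\eta=1/(4(L+1)^2)$. Assign to each node $\nu$ an independent uniform vector $\theta_\nu\in\{-1,1\}^d$. By Hoeffding's inequality, two given nodes have $|\langle\theta_\nu,\theta_{\nu'}\rangle|>\eta d$ with probability at most $2e^{-\eta^2d/2}$. There are at most $e^{\eta^2d/4}$ nodes. By a union bound we can fix the vectors so that
\begin{equation}\label{eq:orth}
|\langle\theta_\nu,\theta_{\nu'}\rangle|\le\eta d\qquad\text{for all }\nu\ne\nu' .
\end{equation}
Let $a_0=2$ and $a_i=4(-1)^i$ for $i\ge1$, so that $a_0+\dots+a_j=2(-1)^j$. For a leaf $\lambda$ with path $\nu_0,\dots,\nu_L$, define
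\[
s_\lambda=\sum_{i=0}^La_i\theta_{\nu_i},\qquad\Theta_\lambda=\sum_{i=0}^L\theta_{\nu_i}.
\]
Expanding the inner products and using \eqref{eq:orth}, we obtain
\begin{equation}\label{eq:norms}
\|s_\lambda\|^2\le16(L+1)d+4d\le20(L+1)d,
\qquad
\|\Theta_\lambda\|^2\le(L+1)d+\frac d4\le2(L+1)d .
\end{equation}
The paths to $\lambda$ and $\lambda'$ share exactly their nodes of depth at most $j=j(\lambda,\lambda')$. These nodes contribute $2(-1)^jd$ to $\langle\Theta_\lambda,s_{\lambda'}\rangle$. There are at most $(L+1)^2$ other terms, each of absolute value at most $4\eta d$. Therefore
\begin{equation}\label{eq:sign}
(-1)^{j(\lambda,\lambda')}\,\langle\Theta_\lambda,s_{\lambda'}\rangle\ \ge\ 2d-d=d .
\end{equation}
Different leaves have different shifts. Indeed, $|\langle\theta_\lambda,s_\lambda\rangle|\ge(4-4L\eta)d>3d$, whereas $|\langle\theta_\lambda,s_{\lambda'}\rangle|\le4(L+1)\eta d<d$ for $\lambda'\ne\lambda$.

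\medskip\noindent{\bf Sites and pairs.}
For $y\in\Z$ let $f(y)=\max\{m-|y|,0\}$. Then $\sum_yf(y)^2=\zeta\ge2m^3/3$. For $x\in\Z^d$ put
\[
w(x)=M\prod_{i=1}^df(x_i)^2,\qquad\pi(x)=\frac{w(x)}{M\zeta^d}.
\]
Thus $\pi$ is a product distribution on $\Z^d$. Let
\[
V^\pm=\{(x,k,\pm):\ x\in\Z^d,\ 1\le k\le w(x)\},
\]
so that $|V|=2M\zeta^d$. The set $\Pi_\lambda$ consists of the pairs
\[
\bigl((x,k,-),\ (x+s_\lambda,k,+)\bigr)\qquad\text{with }1\le k\le\min\{w(x),\,w(x+s_\lambda)\}.
\]
No two of these pairs share a site. Since the shifts are distinct, no pair belongs to two leaves.

It remains to count the pairs. We have $\sum_y(f(y)-f(y+1))^2=2m$. By the triangle inequality, $\sum_y(f(y)-f(y+t))^2\le2mt^2$ for every integer $t$. Hence
\[
A(t):=\frac1\zeta\sum_yf(y)f(y+t)\ \ge\ 1-\frac{mt^2}\zeta\ \ge\ 1-\frac{3t^2}{2m^2},
\]
and $0\le A(t)\le1$. Write $s=s_\lambda$. By \eqref{eq:norms} and $m^2\ge256(L+1)d$,
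\[
\sum_x\sqrt{\pi(x)\pi(x+s)}=\prod_{i=1}^dA(s_i)\ \ge\ 1-\frac{3\|s\|^2}{2m^2}\ \ge\ \frac78 .
\]
By Cauchy--Schwarz,
\[
\frac12\sum_x|\pi(x)-\pi(x+s)|\ \le\ \Bigl(\sum_x\bigl(\sqrt{\pi(x)}-\sqrt{\pi(x+s)}\bigr)^2\Bigr)^{1/2}\ \le\ \Bigl(2-2\cdot\frac78\Bigr)^{1/2}=\frac12 .
\]
So $\sum_x\min\{\pi(x),\pi(x+s)\}\ge1/2$, and $|\Pi_\lambda|\ge M\zeta^d/2=|V|/4$. This proves (g1).

\medskip\noindent{\bf Potentials.}
For a site $v=(x,k,\pm)$, define
\[
F_\lambda(v)=\frac{\langle\Theta_\lambda,x\rangle}d,\qquad h_\lambda(v)=\frac W2+\lfloor F_\lambda(v)\rfloor .
\]
If $v$ is uniform in $V$, then $x$ has distribution $\pi$. Its coordinates are independent, have mean zero, and are bounded by $m\le17\sqrt{d(L+1)}$ in absolute value. So $F_\lambda$ has mean zero and, by \eqref{eq:norms}, variance at most
\[
\frac{m^2\|\Theta_\lambda\|^2}{d^2}\le578(L+1)^2 .
\]
If $h_\lambda(v)\notin[0,W]$, then $|F_\lambda(v)|>W/2=100(L+1)$. By Chebyshev's inequality this has probability at most $578/10^4<1/16$. This proves (g2).

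Finally, for $(v^-,v^+)\in\Pi_{\lambda'}$ we have $F_\lambda(v^+)-F_\lambda(v^-)=\langle\Theta_\lambda,s_{\lambda'}\rangle/d$. If two reals differ by at least $1$, so do their floors, in the same direction. Thus \eqref{eq:sign} gives (g3). \qed

\section{Proof of Lemma~\ref{lem:unfold}}\label{sec:unfold}

(i) Whatever its label, an arc $u\to v$ provides a perfect matching between the $(W+1)T$ left vertices of $u$ and the $(W+1)T$ right vertices of $v$. Use both arcs on each of the $k$ pairs, and use the $WT$ base edges at every other site. The result is a matching with $T(W|V|+2k)$ edges.

\smallskip\noindent
(ii) Take every left vertex $(v,i,a)$ with $i\le h(v)$ and every right vertex $(v,i,a)$ with $i>h(v)$. For fixed $v$ and $a$, this selects $W$ vertices if $0\le h(v)\le W$, and $W+1$ vertices otherwise. Add all left vertices of the sites in $Z$. At most $T(W|V|+k+(W+1)|Z|)$ vertices have been selected.

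Every base edge is covered. So is every edge of an arc whose tail lies in $Z$. Any other arc $u\to v$ has $h(u)\ge h(v)+1$. Its edge from left $(u,i,a)$ to right $(v,i-1,a+z)$ could be uncovered only if $h(u)<i\le h(v)+1$, which is impossible. The selected vertices form a vertex cover, and their number bounds $\mu$. \qed

\end{document}
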